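\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gap}{\mathcal{G}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\cl}{\overline}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{supp}

\begin{document}

\title[Runge approximation and solvability]{Runge approximation and unrestricted solvability of $p$-Poisson equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J92; 31C45; 35R06; 41A30}
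\keywords{$p$-Laplacian, Runge approximation, measure data, renormalized solution, barrier}

\begin{abstract}
We prove Runge's approximation theorem for $p$-harmonic functions, in every dimension and for every $1<p<\infty$, under the same topological condition as for harmonic functions. The proof does not use unique continuation. We also show that $-\Delta_p u=\mu$ has a local renormalized solution for every locally finite signed Radon measure $\mu$ on every open set, with no growth condition. This answers an existence question of Bidaut-V\'eron.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

This paper extends two classical theorems on the Laplacian, those of Runge and Mittag-Leffler type, to the operator
\[
\Delta_p u=\dv\A(\nabla u),\qquad \A(z)=|z|^{p-2}z .
\]
Here $1<p<\infty$, and $\Omega$ is an arbitrary open subset of $\R^n$, $n\ge2$. The first result concerns approximation.

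\begin{theorem}\label{thm:runge}
Let $U\subset\Omega$ be open. The following are equivalent.
\begin{enumerate}
\item Every $p$-harmonic function in $U$ is the limit, locally uniformly in $U$, of functions that are $p$-harmonic in $\Omega$.
\item No nonempty compact subset of $\Omega\setminus U$ is relatively open in $\Omega\setminus U$.
\end{enumerate}
\end{theorem}

For instance, a $p$-harmonic function in a ball can be approximated by entire $p$-harmonic functions. The second result concerns the equation
\begin{equation}\label{eqn:DE}
-\Delta_p u=\mu\quad\text{in }\Omega .
\end{equation}

\begin{theorem}\label{thm:main}
For every locally finite signed Radon measure $\mu$ on $\Omega$, equation \eqref{eqn:DE} has a local renormalized solution.
\end{theorem}

This notion of solution is recalled in Definition \ref{def:sol}. It includes the validity of \eqref{eqn:DE} in the sense of distributions. The measure may charge sets of zero capacity, and it may grow at any rate near $\partial\Omega$ and near infinity. In particular, every nonnegative Radon measure is the Riesz measure of a $p$-superharmonic function (Corollary \ref{cor:regular}).

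\subsection{Background and contribution of the paper}

For $p=2$ both theorems are classical \cite{Gardiner,Malgrange}. For linear elliptic operators, Lax \cite{Lax} and Malgrange \cite{Malgrange} derived Runge approximation by duality from unique continuation. When $p\ne2$, the solutions do not form a vector space. Moreover, unique continuation for $p$-harmonic functions is still reported as open for $n\ge3$; see \cite{Mercuri}.

For finite measures on bounded sets, \eqref{eqn:DE} was solved in \cite{BG,KM,DMOP}. Bidaut-V\'eron \cite{BV} introduced local renormalized solutions in order to treat infinite measures. Whether they always exist is the question \cite[Problem 2]{BV}, which is recorded as open in \cite[Section 1.2]{Hara}.

Hara \cite{Hara}, building on Ancona \cite{Ancona}, proved global H\"older solvability of the Dirichlet problem. He cuts the measure along layers that accumulate at the boundary and solves finite energy problems for the pieces. He then glues infinitely many of these solutions into a barrier, whose size changes by a fixed factor from one layer to the next. In this way an estimate for finite energy solutions, used infinitely often, handles data of infinite mass.

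Our proof also proceeds layer by layer, but with a different gluing operation. In \cite{Hara} it is the pointwise minimum, and the result is a nonnegative supersolution. By the lower Wolff potential estimate \cite{KM}, no such supersolution exists if $\mu$ grows too fast. Our operation, Theorem \ref{thm:gluing}, joins solutions given on disjoint sets into an exact solution, and changes each of them arbitrarily little.

The mechanism is as follows. We build barriers on an oscillating $p$-harmonic function whose gradient grows by a fixed factor across each of many thin layers. A region of very large gradient acts as a conductor if $p>2$ and as an insulator if $p<2$. The barriers let us prescribe one half of the Cauchy data at the edge of this region: the trace if $p>2$, and the flux if $p<2$. An error in the other half costs almost no energy. This substitutes for unique continuation, and it works only because $p\ne2$.

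Several ingredients come from earlier work. The oscillating function is a separable solution of the type studied by Krol' \cite{Krol}. Rapidly oscillating $p$-harmonic functions were used as building blocks by Wolff \cite{Wolff}. Lemma \ref{lem:gap} is the Prager--Synge identity \cite{PS} for the $p$-energy, and Lemma \ref{lem:geometry} imitates Runge's pole pushing.

\subsection{Comparison with known results}

We know of no earlier Runge theorem for the $p$-Laplacian with $p\neq2$, even for a pair of concentric balls. In inverse problems for this operator, Wolff's explicit solutions have been used instead; see, e.g., \cite{BKS}.

The existence results for \eqref{eqn:DE} known to us all restrict the size of $\mu$. Finite nonnegative measures on $\R^n$ are treated in \cite{Kil}. Infinite measures are admitted under conditions on Wolff potentials \cite{PV}, under trace inequalities \cite{Hara2}, or under a Morrey condition together with a capacity density condition on $\Omega$ \cite{Hara}. Data of arbitrary growth are allowed in \cite{BGV,BV}, but there the equation contains an absorption term $|u|^{q-1}u$ with $q>p-1$. That term gives local a priori bounds which \eqref{eqn:DE} does not have.

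Our results have two limitations. First, Theorem \ref{thm:main} prescribes no boundary values. As noted above, the solution cannot in general be bounded below, even if $\mu\ge0$. Second, we treat only the $p$-Laplacian. For operators with measurable coefficients, Runge approximation can fail already for $p=2$ and $n\ge3$, by \cite{Lax,Miller}.

\subsection*{Organization of the paper}
Section \ref{sec:pre} collects elementary tools. The barriers are constructed in Section \ref{sec:barrier}. Section \ref{sec:gluing} contains the gluing theorem and the proof of Theorem \ref{thm:runge}. Theorem \ref{thm:main} is proved in Section \ref{sec:existence}, and Section \ref{sec:examples} gives some consequences.

\subsection*{Notation}
We write $p'=p/(p-1)$ and $T_j(s)=\max\{-j,\min\{s,j\}\}$. The Lebesgue measure of $E$ is $|E|$, and its indicator function is $\mathbf 1_E$. Balls are open unless called closed, and $cB$ is the concentric dilate of $B$. We fix standard mollifiers $\rho_m\ge0$ supported in $B(0,1/m)$. The letters $c,C$ stand for positive constants, and $f\approx g$ means $cg\le f\le Cg$.

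\section{Preliminaries}\label{sec:pre}

For $z,\xi,\sigma\in\R^n$ put
\[
\E(z,\xi)=(|z|+|\xi|)^{p-2}|\xi|^2,\qquad
\Gap(z,\sigma)=\frac{|z|^p}{p}+\frac{|\sigma|^{p'}}{p'}-z\cdot\sigma ,
\]
with $\E(0,0)=0$. The \emph{gap} $\Gap(z,\sigma)$ is nonnegative and vanishes exactly when $\sigma=\A(z)$. Taylor's formula for $|\cdot|^p$ and $|\cdot|^{p'}$ gives the standard estimates
\begin{gather}
(\A(z+\xi)-\A(z))\cdot\xi\approx\Gap(z+\xi,\A(z))\approx\E(z,\xi),\label{eqn:mono}\\
|\A(z+\xi)-\A(z)|\le C(|z|+|\xi|)^{p-2}|\xi|,\label{eqn:lip}\\
\Gap(z,\A(z)+\sigma)\approx(|z|^{p-1}+|\sigma|)^{p'-2}|\sigma|^2 .\label{eqn:dual}
\end{gather}
Distinguishing whether or not $|\xi|^p\le\eps|z|^p$, we also get
\begin{equation}\label{eqn:young}
|\xi|^p\le\eps|z|^p+C_\eps\,\E(z,\xi)\qquad(\eps>0).
\end{equation}

We use freely the solvability of the Dirichlet problem in $W^{1,p}$ on bounded open sets and the comparison principle. We also use the following consequence of the interior estimates in \cite[Chapter 3]{HKM} and \cite{DiB,Tolksdorf}. A sequence of $p$-harmonic functions that is bounded in $L^q_\loc$ for some $q>0$ is bounded in $C^{1}_\loc$, and a subsequence converges in $C^1_\loc$ to a $p$-harmonic function.

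\begin{lemma}\label{lem:gap}
Let $D$ be a bounded open set, $u\in W^{1,p}(D)$ and $\sigma\in L^{p'}(D;\R^n)$. Let $v\in u+W^{1,p}_0(D)$ solve $\Delta_pv=\dv\sigma$. Then
\[
\int_D\E(\nabla u,\nabla v-\nabla u)\,dx\le C\int_D\Gap(\nabla u,\sigma)\,dx .
\]
\end{lemma}

\begin{proof}
Since $\Gap(\nabla v,\A(\nabla v))=0$, we have
\[
\Gap(\nabla u,\sigma)=\Gap(\nabla u,\A(\nabla v))+\Gap(\nabla v,\sigma)-(\sigma-\A(\nabla v))\cdot\nabla(u-v).
\]
The last term has integral zero and the middle term is nonnegative. By \eqref{eqn:mono}, the first term on the right is comparable to $\E(\nabla u,\nabla v-\nabla u)$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\{u_m\}$ be bounded in $W^{1,p}(U)$. Suppose that $\Delta_pu_m=-\dv F_m$ in $U$, where $\{F_m\}$ converges in $L^{p'}(U)$. Then a subsequence of $\{u_m\}$ converges in $W^{1,p}_\loc(U)$.
\end{lemma}

\begin{proof}
Along a subsequence, $u_m\to u$ weakly in $W^{1,p}(U)$ and strongly in $L^p_\loc(U)$. Test the equation with $\varphi(u_m-u)$, where $0\le\varphi\in C_c^\infty(U)$. By \eqref{eqn:mono}, $\int\varphi\,\E(\nabla u,\nabla u_m-\nabla u)\,dx\to0$. Now use \eqref{eqn:young}.
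\end{proof}

Let $\ell$ be a linear functional on a space of Sobolev functions, and suppose that $|\ell(\varphi)|\le M\|\nabla\varphi\|_{L^p(E)}$. By the Hahn--Banach theorem, $\ell(\varphi)=\int_EF\cdot\nabla\varphi\,dx$ for some $F$ with $\|F\|_{L^{p'}(E)}\le M$. We say that $F$ \emph{represents $\ell$ on $E$}. A norm convergent sequence of such functionals can be represented by a convergent sequence of fields: represent the limit and the differences separately.

We exhaust an open set $\Omega$ by the compact sets
\[
K(\Omega,s)=\{x: |x|\le s,\ \dist(x,\R^n\setminus\Omega)\ge1/s\},\qquad s>0 .
\]
The complement of $K(\Omega,s)$ is the union of $\{|x|>s\}$ and of balls centered outside $\Omega$. Therefore
\begin{equation}\label{eqn:exhaust}
\text{every bounded component of $\R^n\setminus K(\Omega,s)$ meets $\R^n\setminus\Omega$.}
\end{equation}

Finally, write a locally finite measure as $\mu=\mu_0+\mu_s$, where $\mu_0$ does not charge sets of zero $p$-capacity and $\mu_s=\mu_s^+-\mu_s^-$ is concentrated on such a set. By \cite[Theorem 2.1]{BGO}, a finite measure on a bounded open set $V$ does not charge sets of zero $p$-capacity if and only if it belongs to $L^1(V)+W^{-1,p'}(V)$. In that case its pairing with a bounded function in $W_0^{1,p}(V)$ is the integral of the quasicontinuous representative.

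\begin{definition}[\cite{DMOP,BV}]\label{def:sol}
Let $u$ be measurable and finite a.e., with $T_j(u)\in W^{1,p}_\loc(\Omega)$ for all $j>0$. Define $\nabla u=\nabla T_j(u)$ on $\{|u|<j\}$. We call $u$ a \emph{local renormalized solution} to \eqref{eqn:DE} if the following hold.
\begin{enumerate}
\item If $p\le n$, then $|u|^{p-1}\in L^s_\loc(\Omega)$ for $1\le s<n/(n-p)$ and $|\nabla u|^{p-1}\in L^r_\loc(\Omega)$ for $1\le r<n/(n-1)$. If $p>n$, then $u\in W^{1,p}_\loc(\Omega)$.
\item For all $\varphi\in C_c^\infty(\Omega)$ and all Lipschitz $\beta\colon\R\to\R$ with $\spt\beta'$ compact,
\begin{multline*}
\int\A(\nabla u)\cdot\nabla(\beta(u)\varphi)\,dx\\
=\int\beta(u)\varphi\,d\mu_0+\beta(+\infty)\int\varphi\,d\mu_s^+-\beta(-\infty)\int\varphi\,d\mu_s^- .
\end{multline*}
\end{enumerate}
\end{definition}

\section{Construction of oscillating barriers}\label{sec:barrier}

In this section and the next we assume $p\ne2$. The goal here is Theorem \ref{thm:barrier}. We use the coordinates
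\[
x=e^{-t}(\omega\sin\theta,\cos\theta),\qquad t\in\R,\quad0<\theta<\pi,\quad\omega\in S^{n-2}.
\]
If $n=2$, then $\omega=\pm1$ and derivatives in $\omega$ are omitted. Fix $0<\theta_0<\pi/2$ and $t_0>1$. Set $I=(\theta_0,\pi-\theta_0)$ and
\[
\Sigma=\{0<t<t_0,\ \theta\in I\},\qquad\Gamma=\{t=0,\ \theta\in I\}.
\]
Let $X$ be the space of all $\varphi\in W^{1,p}(\Sigma)$ with zero trace on $\partial\Sigma\setminus\Gamma$, normed by $\|\nabla\varphi\|_{L^p(\Sigma)}$. The functions in $C^\infty(\cl\Sigma)$ that vanish near $\partial\Sigma\setminus\Gamma$ form a dense subspace $X_c$. For $\sigma\in L^{p'}(\Sigma;\R^n)$, define $\ell[\sigma]\in X^*$ by
\[
\ell[\sigma](\varphi)=\int_\Sigma\sigma\cdot\nabla\varphi\,dx .
\]
If $\dv\sigma=0$, this functional is the flux of $\sigma$ through $\Gamma$.

\begin{theorem}\label{thm:barrier}
There are an increasing bi-Lipschitz function $y_\infty$ on $\cl I$ and a function $k\in L^\infty(I)$, nonzero a.e., with the following property. Let $G\in C_c^\infty(\R\times S^{n-2})$ and put $g=G(y_\infty(\theta),\omega)$. Then there are $p$-harmonic functions $H_j\in W^{1,p}(\Sigma)$ such that:
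\begin{enumerate}
\item $|\nabla H_j|\to\infty$ in measure on $\Sigma$.
\item The traces $H_j|_\Gamma$ are uniformly Lipschitz and converge uniformly. The limit is $g$ if $p>2$, and $0$ if $p<2$.
\item The fluxes $\ell[\A(\nabla H_j)]$ converge in the norm of $X^*$. If $p<2$, the limit is $\varphi\mapsto\int_\Gamma kg\varphi\,d\theta\,d\omega$.
\end{enumerate}
\end{theorem}

The proof rests on two lemmas. Below, $\lambda$ is a large parameter, and constants depend only on $n$, $p$, $\theta_0$ and $t_0$. We write
\[
\Lambda=e^{\lambda t},\qquad\gamma=(p-2)\lambda+p-n,\qquad[w]=|\nabla w|+\lambda^{-1}|D^2w| .
\]
The first lemma provides an oscillating solution at which the linearized operator can be diagonalized exactly.

\begin{lemma}\label{lem:background}
For large $\lambda$ there are a $p$-harmonic function $h\in C^\infty(\cl\Sigma)$ and smooth functions $b,y,c_1,c_2$ of $\theta\in\cl I$ such that:
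\begin{enumerate}
\item $|h|\le C\Lambda/\lambda$, $|\nabla h|\approx\Lambda$ and $[h]\le C\Lambda$. For each $\varphi\in X_c$, we have $\ell[\A(\nabla h)](\varphi)\to0$ as $\lambda\to\infty$.
\item $y(\theta_0)=0$, $y'\approx c_1\approx c_2\approx1$, $|b|\le C/\lambda$, $|b'|\le C$ and $|b''|+|y''|\le C\lambda$.
\item In the coordinates $(\tau,y,\omega)$, where $\tau=t+b(\theta)$,
\begin{multline}\label{eqn:form}
D\A(\nabla h)\nabla w\cdot\nabla\varphi\,dx\\
=e^{\gamma\tau}\bigl(c_1w_\tau\varphi_\tau+w_y\varphi_y+c_2\nabla_\omega w\cdot\nabla_\omega\varphi\bigr)\,d\tau\,dy\,d\omega .
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(\theta)$ and $R(\theta)>0$ solve
\begin{equation}\label{eqn:ode}
a\psi'=(p-1)\lambda+q\cos\psi,\qquad
a\frac{R'}{R}=(p-2)\lambda\sin\psi\cos\psi+q\sin\psi
\end{equation}
with $\psi(\theta_0)=0$ and $R(\theta_0)=1$, where
\[
a=1+(p-2)\sin^2\psi,\qquad q=(p-n)\cos\psi-(n-2)\cot\theta\sin\psi .
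\]
Since $a\approx1$ and $|q|\le C$, the solution exists on $\cl I$, and $|\psi'|+|R'/R|\le C\lambda$. Define $b$ by $b(\theta_0)=0$ and $b'=(p-2)a^{-1}\sin\psi\cos\psi$. By \eqref{eqn:ode},
\[
(p-1)\lambda b'=\tfrac{p-2}{2}(\sin^2\psi)'+O(1),\qquad(\log R)'=\lambda b'+O(1).
\]
Hence $|b|\le C/\lambda$ and $R\approx1$. Clearly $|b'|\le C$ and $|b''|\le C\lambda$.

Put $S=\sin^{n-2}\theta$, so that $dx=e^{-nt}S\,dt\,d\theta\,d\omega$. Put also $Y=SR^{p-1}\sin\psi$ and $\gamma_1=(p-1)\lambda+p-n$. From \eqref{eqn:ode} and $a=\cos^2\psi+(p-1)\sin^2\psi$ we get
\[
(R\cos\psi)'=-\lambda R\sin\psi,\qquad Y'=\gamma_1SR^{p-1}\cos\psi .
\]
Set $h=\lambda^{-1}e^{\lambda t}R\cos\psi$. With $e_t,e_\theta$ the unit coordinate vectors, the first identity gives
\[
\nabla h=e^{(\lambda+1)t}R\,\nu,\qquad\nu=\cos\psi\,e_t-\sin\psi\,e_\theta .
\]
The bounds on $h$ follow. For $\varphi\in X_c$, the second identity and integration by parts give
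\[
\ell[\A(\nabla h)](\varphi)
=\int e^{\gamma_1t}\Bigl(\frac{Y'}{\gamma_1}\varphi_t-Y\varphi_\theta\Bigr)dt\,d\theta\,d\omega
=\frac1{\gamma_1}\int_\Gamma Y\varphi_\theta\,d\theta\,d\omega .
\]
Thus $h$ is $p$-harmonic and (1) holds.

Next, $D\A(\nabla h)=|\nabla h|^{p-2}(\mathrm{Id}+(p-2)\nu\otimes\nu)$. The $(t,\theta)$ block of $\mathrm{Id}+(p-2)\nu\otimes\nu$ has determinant $p-1$, lower right entry $a$, and off-diagonal entry $-ab'$. Complete the square and put $J=SR^{p-2}e^{-\gamma b}$. In the coordinates $(\tau,\theta,\omega)$, the left side of \eqref{eqn:form} becomes
\[
e^{\gamma\tau}J\Bigl(\frac{p-1}{a}w_\tau\varphi_\tau+aw_\theta\varphi_\theta+\frac{\nabla_\omega w\cdot\nabla_\omega\varphi}{\sin^2\theta}\Bigr)d\tau\,d\theta\,d\omega .
\]
Here $J\approx1$ and $|J'|\le C\lambda$. Now (2) and (3) hold with $y'=1/(aJ)$, $c_1=(p-1)J^2$ and $c_2=aJ^2/\sin^2\theta$.
\end{proof}

Let $\Lin w=\dv(D\A(\nabla h)\nabla w)$. Since $c_1$ and $c_2$ depend only on $y$, \eqref{eqn:form} yields
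\begin{equation}\label{eqn:L}
\Lin w=P\Bigl(w_{\tau\tau}+\gamma w_\tau+\frac{w_{yy}+c_2\Delta_\omega w}{c_1}\Bigr),\qquad P\approx\Lambda^{p-2}.
\end{equation}
If $|\nabla w|\le|\nabla h|/2$, Taylor's formula applied to $\Delta_pu=\operatorname{tr}(D\A(\nabla u)D^2u)$ gives
\begin{equation}\label{eqn:remainder}
\begin{split}
|\Delta_p(h+w)-\Lin w|
&\le C\Lambda^{p-3}|\nabla w||D^2w|+C\Lambda^{p-4}|D^2h||\nabla w|^2\\
&\le C\lambda\Lambda^{p-3}[w]^2 .
\end{split}
\end{equation}

The operator $\Lin$ annihilates $1$ and $e^{-\gamma\tau}$. We modulate the first of these if $p>2$ and the second if $p<2$. Put $\kappa=\frac12\min\{1,p-1,|p-2|\}$ and
\[
\begin{array}{lllll}
\Theta=1,&\vartheta=\lambda^{-1},&Z=1,&\eta=1&\text{if }p>2,\\[2pt]
\Theta=\lambda^{-1}e^{-\gamma\tau},&\vartheta=1,&Z=\Lambda^{2-p},&\eta=\lambda^{-1}+\Lambda^{-\kappa}&\text{if }p<2.
\end{array}
\]
In both cases $\Theta\vartheta\approx Z/\lambda$ and $Z\le\Lambda^{1-\kappa}$.

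\begin{lemma}\label{lem:barrier}
There is a constant $\eps_0>0$ such that the following holds for large $\lambda$. Let $\|G\|_{C^2}\le\eps_0^2$, and put $w=\Theta G(y,\omega)$ and $H^0=h+w$. Let $H\in H^0+W^{1,p}_0(\Sigma)$ be $p$-harmonic. Then $|\nabla w|\le CZ$, $|\nabla H^0|\approx\Lambda$, and
\begin{equation}\label{eqn:barrier}
|H-H^0|\le C\lambda^{-1}Z\eta,\qquad|\Delta_pH^0|\le C\lambda\Lambda^{p-2}Z\eta\qquad\text{in }\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
For large $\lambda$, the number $\gamma$ has the sign of $p-2$, and $|\gamma|\ge\frac32\kappa\lambda$. By \eqref{eqn:L}, in both cases
\[
\Lin(\Theta f)=P\Theta\Bigl(f_{\tau\tau}+|\gamma|f_\tau+\frac{f_{yy}+c_2\Delta_\omega f}{c_1}\Bigr).
\]
Define
\[
z=\Theta\bigl(\lambda^{-1}e^{-\tau}+\vartheta e^{-\kappa\lambda\tau}\bigr)>0,\qquad
\Pi=P\Theta+\lambda\Lambda^{p-2-\kappa}Z .
\]
Then $|\Lin w|\le C\eps_0^2\Pi$. Since $e^{\lambda\tau}\approx\Lambda$, we also have
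\[
\Lin z=P\Theta\bigl(\lambda^{-1}(1-|\gamma|)e^{-\tau}+\vartheta\kappa\lambda(\kappa\lambda-|\gamma|)e^{-\kappa\lambda\tau}\bigr)\le-c\,\Pi .
\]
Lemma \ref{lem:background}(2) gives $[\tau]+[y]\le C$. Hence
\[
[w]\le C\eps_0^2Z,\qquad[z]\le C\lambda z\le CZ\eta\le CZ .
\]
For small $\eps_0$ and $|s|\le\eps_0$, we may therefore apply \eqref{eqn:remainder} to $w+sz$. As $\lambda\Lambda^{p-3}Z^2\le\Pi$, we obtain
\[
|\Delta_p(H^0+sz)-s\Lin z|\le C\eps_0^2\Pi .
\]
So for small $\eps_0$ the function $H^0+\eps_0z$ is a supersolution and $H^0-\eps_0z$ is a subsolution. The comparison principle gives $|H-H^0|\le\eps_0z$, which is the first bound in \eqref{eqn:barrier}. The case $s=0$ gives the second, because $\Pi\le C\lambda\Lambda^{p-2}Z\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Choose $\lambda_j\to\infty$ along which $y$ converges uniformly and $(p-2)c_1y'$ converges weakly$^*$ in $L^\infty(I)$. Call the limits $y_\infty$ and $k$. By Lemma \ref{lem:background}(2), $y_\infty$ is bi-Lipschitz and $|k|\approx1$.

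Multiplying $H_j$ by $M>0$ multiplies its trace by $M$ and its flux by $M^{p-1}$. We may thus assume $\|G\|_{C^2}\le\eps_0^2$. Let $H=H_j$ be the function in Lemma \ref{lem:barrier} for $\lambda=\lambda_j$. Its trace on $\Gamma$ is that of $H^0$, so (2) holds.

Put $v=H-H^0$, and let $\alpha\in\{-p,p-2\}$. We have
\[
\int_\Sigma(\A(\nabla H)-\A(\nabla H^0))\cdot\nabla(\Lambda^\alpha v)\,dx=\int_\Sigma\Lambda^\alpha v\,\Delta_pH^0\,dx .
\]
With $W=\Lambda+|\nabla v|$, it follows from \eqref{eqn:mono}, \eqref{eqn:lip} and \eqref{eqn:barrier} that
\[
\int_\Sigma\Lambda^\alpha W^{p-2}|\nabla v|^2
\le C_0\int_\Sigma\Lambda^\alpha W^{p-2}|\nabla v|Z\eta+C\int_\Sigma\Lambda^{\alpha+p-2}Z^2\eta^2 .
\]
Where $|\nabla v|\ge2C_0Z\eta$, the first term on the right is absorbed by the left side. Elsewhere $W\approx\Lambda$, and it is bounded by a multiple of the second term. Hence
\begin{equation}\label{eqn:cacc}
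\int_\Sigma\Lambda^\alpha W^{p-2}|\nabla v|^2\,dx\le C\int_\Sigma\Lambda^{\alpha+p-2}Z^2\eta^2\,dx .
\end{equation}
Take $\alpha=-p$ and put $\xi=|\nabla v|/\Lambda$. Then
\[
\int_\Sigma(1+\xi)^{p-2}\xi^2\,dx\le C\int_\Sigma\Lambda^{-2\kappa}\,dx\le\frac C\lambda .
\]
So $\xi\to0$ in measure. Since $|\nabla H|\ge(c-\xi)\Lambda$, this proves (1). On the first layer $\Sigma_\lambda=\Sigma\cap\{t<1/\lambda\}$ we have $\Lambda\le e$, so the same inequality gives
\[
\int_{\Sigma_\lambda}|\nabla H|^p\,dx\le C/\lambda .
\]

We turn to (3). Write $\ell_j=\ell[\A(\nabla H_j)]$. For $\varphi\in X$ we have $\ell_j(\varphi)=\ell_j((1-\lambda t)_+\varphi)$, since $H$ is $p$-harmonic. Integration in $t$ gives
\[
\|\varphi\|_{L^p(\Sigma_\lambda)}\le C\lambda^{-1/p}\|\varphi\|_{L^p(\Gamma)}+C\lambda^{-1}\|\varphi\|_X .
\]
By H\"older's inequality on $\Sigma_\lambda$,
\begin{equation}\label{eqn:flux}
|\ell_j(\varphi)|\le C\lambda_j^{-1/p'}\|\varphi\|_X+C\|\varphi\|_{L^p(\Gamma)} .
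\end{equation}
Pass to a subsequence such that $\ell_j\to\ell$ weakly in $X^*$. The trace operator $X\to L^p(\Gamma)$ is compact. So if $\varphi_j\to\varphi$ weakly in $X$, then $\ell_j(\varphi_j-\varphi)\to0$ by \eqref{eqn:flux}, and hence $(\ell_j-\ell)(\varphi_j)\to0$. As $X$ is reflexive, $\ell_j\to\ell$ in norm.

It remains to identify $\ell$ when $p<2$. By \eqref{eqn:lip} and \eqref{eqn:cacc} with $\alpha=p-2$,
\[
\int_\Sigma|\A(\nabla H)-\A(\nabla H^0)|^2
\le C\int_\Sigma\Lambda^{p-2}W^{p-2}|\nabla v|^2\le C\int_\Sigma\eta^2\to0 .
\]
Moreover,
\[
|\A(\nabla H^0)-\A(\nabla h)-D\A(\nabla h)\nabla w|\le C\Lambda^{p-3}Z^2=C\Lambda^{1-p},
\]
which tends to zero in $L^1(\Sigma)$. Let $\varphi\in X_c$. By Lemma \ref{lem:background}(1), $\ell(\varphi)$ is therefore the limit of $\int_\Sigma D\A(\nabla h)\nabla w\cdot\nabla\varphi\,dx$. In \eqref{eqn:form} we have $e^{\gamma\tau}w_\tau=-(\gamma/\lambda)G$, while $e^{\gamma\tau}w_y$ and $e^{\gamma\tau}\nabla_\omega w$ are $O(1/\lambda)$. Integrating in $\tau$, we find that this integral equals
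\[
\frac\gamma\lambda\int_\Gamma c_1y'\,G(y,\omega)\,\varphi\,d\theta\,d\omega+O(1/\lambda).
\]
Since $\gamma/\lambda\to p-2$, the limit is $\int_\Gamma kg\varphi\,d\theta\,d\omega$.
\end{proof}

\section{Gluing of finite energy solutions}\label{sec:gluing}

In this section we prove Theorem \ref{thm:gluing} and deduce Theorem \ref{thm:runge} from it. We work with sequences, because Section \ref{sec:existence} needs bounds that are uniform under mollification of the measure.

\begin{definition}
A \emph{cluster} is a finite, possibly empty, union of disjoint closed balls. Let $Q$ be a cluster contained in a compact set $K$. A sequence $\{u_m\}$ is \emph{$Q$-tame near $K$} if there is an open set $U\supset K$ such that each $u_m$ belongs to $W^{1,p}_\loc(U)$ and is $p$-harmonic in $U\setminus Q$, and the sequence is locally uniformly bounded in $U\setminus Q$.
\end{definition}

\begin{theorem}\label{thm:gluing}
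Let $K\subset K'$ be compact sets such that no component of $\R^n\setminus K$ is contained in $K'$. Let $\{u_m\}$ be $Q$-tame near $K$, and let $\eps>0$. Then, after passing to a subsequence, there is a sequence $\{u_m'\}$, $Q$-tame near $K'$, such that
\[
\Delta_pu_m'=\Delta_pu_m\quad\text{and}\quad|u_m'-u_m|\le\eps
\]
in a neighborhood of $K$ that does not depend on $m$.
\end{theorem}

We need two lemmas. The first moves the gap in a ball onto a neighborhood of a diameter, without changing the Cauchy data on the sphere.

\begin{lemma}\label{lem:move}
Let $B$ be a ball, let $W$ be an open neighborhood of a closed diameter of $B$, and let $\eps>0$. Let $u\in W^{1,p}(B)$, and let $\sigma\in L^{p'}(B;\R^n)$ satisfy $\dv\sigma=0$. Then there are $\tilde u\in u+W_0^{1,p}(B)$ and $\tilde\sigma\in L^{p'}(B;\R^n)$ such that
\begin{equation}\label{eqn:sameflux}
\int_B(\tilde\sigma-\sigma)\cdot\nabla\varphi\,dx=0\qquad\forall\varphi\in W^{1,p}(B)
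\end{equation}
and $\int_{B\setminus W}\Gap(\nabla\tilde u,\tilde\sigma)\,dx<\eps$.
\end{lemma}

\begin{proof}
Choose $0<\delta<1$ such that $\int_{B\setminus e^{-\delta}B}\Gap(\nabla u,\sigma)\,dx<\eps$. After a similarity transformation, which rescales $\eps$ and all these integrals by the same factor, $B=B(0,e^\delta)$ and the diameter lies on the $x_n$-axis. Put
\[
\Sigma^-=\{-\delta<t<0,\ \theta\in I\},\qquad\hat\Sigma=\Sigma^-\cup\Gamma\cup\Sigma,\qquad N=B\setminus\cl{\hat\Sigma}.
\]
Take $\theta_0$ small and $t_0$ large, so that $N\subset W$. The set $N$ is the union of a ball and two cones, and it is a connected Lipschitz domain. Let $\hat X$ be the space of all $\varphi\in W^{1,p}(B)$ that vanish on $N$. Their restrictions to $\Sigma$ lie in $X$.

For a function $G$ to be chosen, take $H_j$ from Theorem \ref{thm:barrier} and write $\ell_j=\ell[\A(\nabla H_j)]$. Let $d_j(\theta,\omega)$ be $H_j|_\Gamma$ minus its uniform limit. Put $\eps_j=\|d_j\|_\infty+1/j$ and $v_j=(1+t/\eps_j)_+d_j$ in $\Sigma^-$. The gradients of $v_j$ are uniformly bounded and are supported in sets of vanishing measure. Hence $v_j\to0$ in $W^{1,p}(\Sigma^-)$.

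\emph{The case $p>2$.} Since $y_\infty$ is bi-Lipschitz, $u$ can be approximated in $W^{1,p}(\Sigma^-)$ by functions $\hat u=\hat G(t,y_\infty(\theta),\omega)$ with $\hat G$ smooth and compactly supported. Take $G=\hat G(0,\cdot,\cdot)$. Represent $\ell[\sigma]-\ell_j$ on $\Sigma$ by fields $F_j$ that converge in $L^{p'}(\Sigma)$. Set
\[
(\tilde u,\tilde\sigma)=
\begin{cases}
\bigl(u+(1+t/\delta)(\hat u-u)+v_j,\ \sigma\bigr)&\text{in }\Sigma^-,\\
\bigl(H_j,\ \A(\nabla H_j)+F_j\bigr)&\text{in }\Sigma .
\end{cases}
\]
By \eqref{eqn:dual}, the gap in $\Sigma$ is at most $C(|\nabla H_j|^{p-1}+|F_j|)^{p'-2}|F_j|^2$. As $p'<2$, this is bounded by $C|F_j|^{p'}$ and tends to zero in measure. By Vitali's theorem its integral tends to zero.

\emph{The case $p<2$.} Consider the linear space of functionals $\varphi\mapsto\int_\Gamma kg\varphi\,d\theta\,d\omega$ obtained as $G$ varies. If $\varphi\in X$ is annihilated by all of them, then its trace vanishes, so $\varphi\in W_0^{1,p}(\Sigma)$ and $\ell[\sigma](\varphi)=0$. Since $X$ is reflexive, $\ell[\sigma]$ lies in the closure of this space. We can thus choose $G$ so that $\lim_j\|\ell[\sigma]-\ell_j\|_{X^*}$ is as small as we please.

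For $\varphi\in\hat X$, the reflection $\varphi^*=(1-t/\delta)_+\varphi(-t,\theta,\omega)$ lies in $X$ and has the same trace on $\Gamma$ as $\varphi$. By Poincar\'e's inequality in $\theta$,
\[
|(\ell[\sigma]-\ell_j)(\varphi)|=|(\ell[\sigma]-\ell_j)(\varphi^*)|
\le C_\delta\|\ell[\sigma]-\ell_j\|_{X^*}\|\nabla\varphi\|_{L^p(\Sigma^-)} .
\]
So $\ell[\sigma]-\ell_j$, as a functional on $\hat X$, is represented on $\Sigma^-$ by a field $F_j$ of small norm. Set
\[
(\tilde u,\tilde\sigma)=
\begin{cases}
(u+v_j,\ \sigma+F_j)&\text{in }\Sigma^-,\\
(u+H_j,\ \A(\nabla H_j))&\text{in }\Sigma .
\end{cases}
\]
By \eqref{eqn:mono}, the gap in $\Sigma$ is at most $C\E(\nabla H_j,\nabla u)$. As $p<2$, this is bounded by $C|\nabla u|^p$ and tends to zero in measure. Again its integral tends to zero.

\emph{Conclusion.} In both cases a suitable choice of $G$, and then of $j$, makes $(\nabla\tilde u,\tilde\sigma)$ arbitrarily close to $(\nabla u,\sigma)$ in $L^p(\Sigma^-)\times L^{p'}(\Sigma^-)$. By the choice of $\delta$, we can therefore arrange that $\int_{\hat\Sigma}\Gap(\nabla\tilde u,\tilde\sigma)\,dx<\eps$.

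The two traces of $\tilde u$ on $\Gamma$ agree, and $\tilde u=u$ on $\{t=-\delta\}$. Reflecting across the other faces of $\hat\Sigma$ and cutting off, we extend $\tilde u-u$ to an element of $W^{1,p}_0(B)$.

By construction, the functional $\varphi\mapsto\int_{\hat\Sigma}(\tilde\sigma-\sigma)\cdot\nabla\varphi\,dx$ on $W^{1,p}(B)$ vanishes on $\hat X$. It thus depends only on $\varphi|_N$, and it vanishes on constants. By the extension theorem and Poincar\'e's inequality for $N$, it is represented on $N$ by some field $F$. Setting $\tilde\sigma=\sigma-F$ in $N$ gives \eqref{eqn:sameflux}.
\end{proof}

A \emph{move} in an open set $O$ is a map of sets
\[
A\mapsto(A\setminus B)\cup(B\cap W),
\]
where $B$ and $W$ are as in Lemma \ref{lem:move} and $\cl B\subset O$. We write $A\rightsquigarrow A'$ if $\Psi(A)\subset A'$ for a finite, possibly empty, composition $\Psi$ of moves. Each such $\Psi$ preserves inclusions and satisfies $\Psi(A\cup E)\subset\Psi(A)\cup E$. Hence $\rightsquigarrow$ is transitive, and
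\begin{equation}\label{eqn:union}
A_1\rightsquigarrow A'\ \text{ and }\ A_2\rightsquigarrow A'\quad\text{imply}\quad A_1\cup A_2\rightsquigarrow A' .
\end{equation}

\begin{lemma}\label{lem:geometry}
Let $O$ be open and connected, let $A\subset O$ be compact, and let $B_0\subset O$ be a ball. Then $A\rightsquigarrow B_0$ by moves in $O$.
\end{lemma}

\begin{proof}
We first show that $B\rightsquigarrow\frac9{10}B$ whenever $2B\subset O$. We may take $B=B(0,1)$. Write $x=(x',x_n)$, and make the move in $B$ with $W=\{|x'|<\frac1{10}\}$. Let $B^\pm=B(\pm\frac45e_n,\frac3{10})$. Then
\[
(B\cap W)\setminus(B^+\cup B^-)\subset\{|x'|<\tfrac1{10},\ |x_n|\le\tfrac35\}\subset\tfrac9{10}B .
\]
The closed diameters of $B^\pm$ parallel to $e_1$ lie in $\frac9{10}B$, since $(\frac45)^2+(\frac3{10})^2<(\frac9{10})^2$. Two more moves, in $B^\pm$ with the neighborhood $\frac9{10}B$, prove the claim.

It follows that $B(x,r)\rightsquigarrow B(\tilde x,r)$ if $B(x,2r)\subset O$ and $|x-\tilde x|\le r/10$. Following a path in $O$ to the center of $B_0$, we see that each $x\in A$ has a radius $r>0$ with $B(x,r)\rightsquigarrow B_0$. Compactness and \eqref{eqn:union} finish the proof.
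\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
We pass to subsequences without relabeling.

\emph{Step 1: cutting off.} Let $U$ be the open set in the definition of tameness. Replace $u_m$ by $\chi u_m$, where $\chi\in C_c^\infty(U)$ equals $1$ on an open set $U_0\supset K$. We may assume that $\{u_m\}$ converges in $W^{1,p}_\loc(\R^n\setminus Q)$. The distribution $\Delta_pu_m$ is supported in $Q\cup L$, where $L=\spt\chi\setminus U_0$.

The compact set $L$ meets finitely many components $O_i$ of $\R^n\setminus K$. By assumption, there are balls $B_i$ with $\cl{2B_i}\subset O_i\setminus K'$. Choose smooth connected open sets $V_i\Subset O_i$ containing $(L\cap O_i)\cup\cl{2B_i}$. The distributions $(\Delta_pu_m)|_{O_i}$ are supported in $L\cap O_i$ and converge in $W^{1,p}(V_i)^*$. Let $\varphi_{B_i}$ denote the mean of $\varphi$ over $B_i$. By Poincar\'e's inequality, the functionals
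\[
\varphi\mapsto\langle(\Delta_pu_m)|_{O_i},\,\varphi-\varphi_{B_i}\rangle
\]
are represented on $V_i$ by a convergent sequence of fields. Let $F_m$ be the sum of these fields, extended by zero. It vanishes outside $A_0=\bigcup_i\cl{V_i}$, and
\[
f_m:=\dv(\A(\nabla u_m)+F_m)\quad\text{is supported in }Q\cup\textstyle\bigcup_i\cl{B_i}.
\]

\emph{Step 2: the geometry.} The sets $O_i\setminus\cl{B_i}$ are connected. Apply Lemma \ref{lem:geometry} in each of them to the compact set $\cl{V_i}\setminus2B_i$ and a ball in $2B_i\setminus\cl{B_i}$. By \eqref{eqn:union}, there are moves $(\mathsf B_j,W_j)$, $1\le j\le J$, in $\bigcup_i(O_i\setminus\cl{B_i})$ such that the sets
\[
A_j=(A_{j-1}\setminus\mathsf B_j)\cup(\mathsf B_j\cap W_j)
\]
satisfy $A_J\subset\bigcup_i2B_i$.

Fix a ball $D$ containing $K'$, $\spt\chi$, $A_0$ and all $\cl{\mathsf B_j}$. Fix an open set $U_1$ with $K\subset U_1\subset U_0$ that meets neither $A_0$ nor any $\cl{\mathsf B_j}$. Enlarge the balls of $Q$ slightly to get a cluster $Q^+\subset U_1$.

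\emph{Step 3: performing the moves.} Let $0<\eps_1<1$. Starting from $(u_m^0,F_m^0)=(u_m,F_m)$, we construct $u_m^j\in W^{1,p}_0(D)$ and $F_m^j$ such that:
\begin{enumerate}
\item[(a)] $\dv(\A(\nabla u_m^j)+F_m^j)=f_m$ in $D$;
\item[(b)] $F_m^j$ vanishes outside $A_j$ and converges in $L^{p'}(D)$ as $m\to\infty$;
\item[(c)] $\{u_m^j\}_m$ is bounded in $W^{1,p}(D\setminus Q^+)$;
\item[(d)] $\|u_m^j-u_m^{j-1}\|_{W^{1,p}(U_1\setminus Q^+)}\le\eps_1$ for $j\ge1$.
\end{enumerate}
Suppose this is done for $j-1$. Since $f_m=0$ near $\cl{\mathsf B_j}$, Lemma \ref{lem:compact} lets us assume that $u_m^{j-1}\to u$ in $W^{1,p}(\mathsf B_j)$. Then $\sigma_m=\A(\nabla u_m^{j-1})+F_m^{j-1}$ converges in $L^{p'}(\mathsf B_j)$ to a divergence-free field $\sigma$. Apply Lemma \ref{lem:move} to $(u,\sigma)$ with a small tolerance $\eps_2$. Extend $\tilde u-u$ and $\tilde\sigma-\sigma$ by zero, and put
\[
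\tilde u_m=u_m^{j-1}+(\tilde u-u),\quad
\tilde\sigma_m=\sigma_m+(\tilde\sigma-\sigma),\quad
F_m^j=\mathbf 1_{A_j}(\tilde\sigma_m-\A(\nabla\tilde u_m)).
\]
By \eqref{eqn:sameflux}, $\dv\tilde\sigma_m=f_m$. Outside $\mathsf B_j$ we have $F_m^j=F_m^{j-1}$, so (b) holds. The function $\Gap(\nabla\tilde u_m,\tilde\sigma_m-F_m^j)$ vanishes outside $\mathsf B_j\setminus W_j$, and its integral is less than $\eps_2$ for large $m$.

Define $u_m^j\in W_0^{1,p}(D)$ by $\Delta_pu_m^j=\dv(\tilde\sigma_m-F_m^j)$. This is (a). By Lemma \ref{lem:gap},
\[
\int_D\E(\nabla\tilde u_m,\nabla u_m^j-\nabla\tilde u_m)\,dx\le C\eps_2 .
\]
The smooth open sets $D\setminus Q^+$ and $D_j=D\setminus(Q^+\cup\cl{\mathsf B_j})$ are connected. So Poincar\'e's inequality holds on them for functions vanishing on $\partial D$. Together with \eqref{eqn:young}, this gives (c). On $D_j$ we have $\tilde u_m=u_m^{j-1}$, whose $W^{1,p}(D_j)$ norm is bounded independently of $m$ and $\eps_2$. Hence \eqref{eqn:young} also gives $\|u_m^j-u_m^{j-1}\|_{W^{1,p}(D_j)}\le\eps_1$ if $\eps_2$ is small. This proves (d).

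\emph{Step 4: conclusion.} Put $u_m'=u_m^J$ and $U'=D\setminus\bigcup_i\cl{2B_i}\supset K'$. By (a) and (b), $u_m'$ is $p$-harmonic in $U'\setminus Q$, and $\Delta_pu_m'=\Delta_pu_m$ in $U_1$.

Fix an open set $U_2$ with $K\cup Q^+\subset U_2\Subset U_1$. In $U_1\setminus Q^+$, the $p$-harmonic functions $u_m$ and $u_m'$ are bounded in $W^{1,p}$ independently of $m$ and $\eps_1$. They are therefore equicontinuous near $\partial U_2$. By (d), their difference has norm at most $J\eps_1$. For small $\eps_1$ we get $|u_m'-u_m|\le\eps$ near $\partial U_2$, and hence in $U_2$ by comparison.

This inequality bounds $\{u_m'\}$ locally in $U_2\setminus Q$, and (c) bounds it locally in $U'\setminus Q^+$. Thus $\{u_m'\}$ is $Q$-tame near $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:runge}]
The case $p=2$ is classical, so let $p\ne2$.

Assume (2). Let $u_0$ be $p$-harmonic in $U$, and let $s,\eps>0$. Put $K_0=K(U,s)$ and $K_i=K(\Omega,s+i)$ for $i\ge1$. We claim that no component $O$ of $\R^n\setminus K_i$ lies in $K_{i+1}$. For $i\ge1$ this follows from \eqref{eqn:exhaust}. For $i=0$, the set $O\setminus U=\cl O\setminus U$ would be compact, relatively open in $\Omega\setminus U$, and nonempty by \eqref{eqn:exhaust}. This contradicts (2).

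Apply Theorem \ref{thm:gluing} repeatedly to constant sequences, with $Q=\emptyset$. We obtain functions $u_i$, $p$-harmonic near $K_i$, such that $|u_{i+1}-u_i|\le2^{-i-1}\eps$ on $K_i$. Their limit is $p$-harmonic in $\Omega$ and differs from $u_0$ by at most $\eps$ on $K(U,s)$. This proves (1).

Conversely, let $E\ne\emptyset$ be compact and relatively open in $\Omega\setminus U$. Then $U\cup E$ is open. Take $\varphi\in C_c^\infty(U\cup E)$ equal to $1$ near $E$, so that $\spt\nabla\varphi\subset U$. The integral $\int\A(\nabla u)\cdot\nabla\varphi\,dx$ vanishes whenever $u$ is $p$-harmonic in $\Omega$. It therefore vanishes for locally uniform limits in $U$ of such functions. It does not vanish for the fundamental solution of $\Delta_p$ with pole in $E$. So (1) fails.
\end{proof}

\section{Existence of solutions for locally finite measures}\label{sec:existence}

We now prove Theorem \ref{thm:main}. Gluing layer by layer will give approximate solutions with local bounds, and the next lemma passes to the limit. The lemma is a local version of the stability theorem of \cite{DMOP}; compare \cite{BV,Malusa}. We include a proof, which uses a test function from \cite{LP}. It is valid for all $1<p<\infty$.

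\begin{lemma}\label{lem:limit}
Let $\Omega_k\Subset\Omega$ be open sets increasing to $\Omega$, and let $m_k\to\infty$ with $1/m_k<\dist(\Omega_k,\R^n\setminus\Omega)$. Let $u_k\in W^{1,p}(\Omega_k)$ solve $-\Delta_pu_k=\rho_{m_k}*\mu$. Suppose that $|u_k|^{p-1}$ and $|\nabla u_k|^{p-1}$ are bounded in $L^r_\loc(\Omega)$ for some $r>1$. Then, along a subsequence, $u_k\to u$ and $\nabla u_k\to\nabla u$ a.e., where $T_j(u)\in W^{1,p}_\loc(\Omega)$ for all $j$ and $u$ satisfies Definition \ref{def:sol}(2).
\end{lemma}

\begin{proof}
Throughout, $0\le\varphi\in C_c^\infty(\Omega)$.

\emph{Step 1: convergence.} Testing with $\varphi T_j(u_k)$ gives $\int\varphi|\nabla T_j(u_k)|^p\le C_\varphi j$. So a subsequence converges a.e.\ to an a.e.\ finite function $u$, and $T_j(u_k)\to T_j(u)$ weakly in $W^{1,p}_\loc$. Since $T_j(u)/j\to0$ in $W^{1,p}_\loc$, the quasicontinuous representative of $u$ is finite outside a set of zero capacity.

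Testing the difference of two equations with $\varphi T_\delta(u_k-u_l)$ gives
\[
\int_{\{|u_k-u_l|<\delta\}}\varphi\,\E(\nabla u_l,\nabla u_k-\nabla u_l)\,dx\le C_\varphi\delta .
\]
By \eqref{eqn:young}, the gradients are locally Cauchy in measure. We may thus assume that $\nabla u_k\to\nabla u$ a.e.\ and $\A(\nabla u_k)\to\A(\nabla u)$ in $L^1_\loc$. In particular, \eqref{eqn:DE} holds in the sense of distributions.

Suppose that $\psi_k\to\psi$ a.e.\ and that $\{\psi_k\}$ is bounded in $W^{1,p}_\loc\cap L^\infty$. Since $\mu_0$ is locally in $L^1+W^{-1,p'}$, we have
\begin{equation}\label{eqn:diffuse}
\int\varphi\psi_k\,(\rho_{m_k}*\mu_0)\,dx\to\int\varphi\psi\,d\mu_0 .
\end{equation}

\emph{Step 2: concentration of energy.} Fix $j$, and put $e_k=|\nabla T_j(u_k)|^p$ and $e=|\nabla T_j(u)|^p$. For $i>j$, let
\[
\psi_k=T_{2j}\bigl(u_k-T_i(u_k)+T_j(u_k)-T_j(u)\bigr).
\]
Then $\nabla\psi_k=0$ on $\{|u_k|>i+4j\}$, so \eqref{eqn:diffuse} applies with $\psi=T_{2j}(u-T_i(u))$. Moreover,
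\begin{multline*}
\A(\nabla u_k)\cdot\nabla\psi_k\ge e_k-\A(\nabla T_j(u_k))\cdot\nabla T_j(u)\\
-\mathbf 1_{\{|u_k|>j\}}|\nabla T_{i+4j}(u_k)|^{p-1}|\nabla T_j(u)| .
\end{multline*}
The second term on the right tends to $-e$ in $L^1_\loc$. The third tends to zero, because $\mathbf 1_{\{|u_k|>j\}}\nabla T_j(u)\to0$ in $L^p_\loc$. Testing with $\varphi\psi_k$ therefore yields
\[
\limsup_{k\to\infty}\int\varphi(e_k-e)
\le\int\varphi\psi\,d\mu_0-\int\psi\A(\nabla u)\cdot\nabla\varphi+2j\int\varphi\,d|\mu_s| .
\]
As $i\to\infty$, the first two terms on the right tend to zero. Also $(e-e_k)_+\to0$ in $L^1_\loc$ by dominated convergence. Hence
\begin{equation}\label{eqn:conc}
\limsup_{k\to\infty}\int\varphi|e_k-e|\,dx\le2j\int\varphi\,d|\mu_s| .
\end{equation}

\emph{Step 3: the identity.} For $\beta\in C^1(\R)$ with $\spt\beta'\subset[-j,j]$, define a distribution by
\[
M_\beta(\varphi)=\int\A(\nabla u)\cdot\nabla(\beta(u)\varphi)\,dx-\int\beta(u)\varphi\,d\mu_0 .
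\]
Testing with $\beta(u_k)\varphi$ and using \eqref{eqn:diffuse}, we find
\begin{equation}\label{eqn:M}
M_\beta(\varphi)=\lim_{k\to\infty}\int\varphi\bigl(\beta(u_k)(\rho_{m_k}*\mu_s)-\beta'(u_k)(e_k-e)\bigr)dx .
\end{equation}
By \eqref{eqn:conc}, $M_\beta$ is a measure with $|M_\beta|\le C|\mu_s|$. If $\beta$ has compact support, then by its definition $M_\beta$ is locally in $L^1+W^{-1,p'}$. It then does not charge sets of zero capacity, so $M_\beta=0$. By linearity, there are measures $\alpha^\pm$ such that
\[
M_\beta=\beta(+\infty)\alpha^+-\beta(-\infty)\alpha^-
\]
for all such $\beta$ and $j$. The choice $\beta=1$ gives $\alpha^+-\alpha^-=\mu_s$.

Let $\beta$ be nondecreasing from $0$ to $1$. Since $(e-e_k)_+\to0$, \eqref{eqn:M} gives $\alpha^+\le\mu_s^+$. Replacing $\beta$ by $\beta(\cdot-i)$ in the definition of $M_\beta$, we get
\[
\alpha^+(\varphi)=\lim_{i\to\infty}\int\varphi\,\beta'(u-i)|\nabla u|^p\,dx\ge0 .
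\]
Likewise $\alpha^-\ge0$. Minimality of the Jordan decomposition now gives $\alpha^+\ge\mu_s^+$, and so $\alpha^\pm=\mu_s^\pm$. The identity for Lipschitz $\beta$ follows by mollifying $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $p=2$, a distributional solution exists by \cite{Malgrange}. Locally it is a Newtonian or logarithmic potential plus a harmonic function, and Lemma \ref{lem:limit} applies to its mollifications. Let $p\ne2$. We may assume that $\Omega$ is connected.

\emph{Step 1: cutting the measure along layers.} The sets $\partial K(\Omega,s)$ are pairwise disjoint. Choose $s_k\uparrow\infty$ such that $K_k=K(\Omega,s_k)$ has nonempty interior $\Omega_k$ and $|\mu|(\partial K_k)=0$. Put $K_0=\emptyset$, and define the open layers $L_k=\Omega_k\setminus K_{k-1}$.

By the Vitali--Besicovitch covering theorem, there is a cluster $P_k\subset L_k$ with $|\mu|(L_k\setminus P_k)\le2^{-k}$. Enlarge its balls slightly to get a cluster $Q_k\subset L_k$, and put $Q=\bigcup_kQ_k$. Then
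\[
\mu=\sum_{k\ge1}\nu_k+\nu,\qquad\nu_k=\mathbf 1_{P_k}\mu,\qquad|\nu|(\Omega)\le1 .
\]
For large $m$, the function $\rho_m*\nu_k$ is supported in $Q_k$. Let $g_m^k\in W^{1,p}_0(L_k)$ solve $-\Delta_pg_m^k=\rho_m*\nu_k$. Testing with $T_j(g_m^k)$ and using Poincar\'e's inequality gives $|\{|g_m^k|>j\}|\le C_kj^{1-p}$. So $\{g_m^k\}_m$ is bounded in $L^{(p-1)/2}(L_k)$, and it is therefore $Q_k$-tame near $Q_k$.

\emph{Step 2: gluing the layers.} We construct infinite index sets $N_1\supset N_2\supset\cdots$ and sequences $\{v_m^k\}_{m\in N_k}$ that are $(Q\cap K_k)$-tame near $K_k$ and satisfy
\[
-\Delta_pv_m^k=\rho_m*(\nu_1+\dots+\nu_k)\ \text{ near }K_k,\qquad
|v_m^k-v_m^{k-1}|\le2^{-k}\ \text{ on }K_{k-1}.
\]
Put $K=K_{k-1}\cup Q_k$. The functions equal to $v_m^{k-1}$ near $K_{k-1}$ and to $g_m^k$ near $Q_k$ form a sequence that is $(Q\cap K_k)$-tame near $K$. Removing a cluster from a connected open set leaves it connected. Hence, by \eqref{eqn:exhaust}, no component of $\R^n\setminus K$ lies in $K_k$. Theorem \ref{thm:gluing} with $K'=K_k$ yields $N_k$ and $v_m^k$.

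Choose increasing $m_k\in N_k$ so large that $1/m_k$ is less than the distance from $K_k$ to $(\R^n\setminus\Omega)\cup(Q\setminus K_k)$. Put $v_k=v_{m_k}^k$. Then
\[
-\Delta_pv_k=\rho_{m_k}*(\mu-\nu)\quad\text{in }\Omega_k .
\]
For $k\ge i$ we have $|v_k-v_{m_k}^i|\le1$ on $K_i$. Thus $\{v_k\}$ is locally uniformly bounded in $\Omega\setminus Q$, and so are its gradients.

Fix a ball $B_0\Subset\Omega_1\setminus Q$. Let $V$ be any smooth connected open set with $B_0\subset V\Subset\Omega$. Constants below may depend on $V$, but not on $k$ or $j$. Since $Q$ meets no $\partial K_i$, there is $0\le\varphi\in C_c^\infty(\Omega)$ with $\varphi=1$ on $V$ and $Q\cap\spt\nabla\varphi=\emptyset$. Testing with $\varphi T_j(v_k)$ gives, for large $k$,
\begin{equation}\label{eqn:vk}
\int_{V\cap\{|v_k|<j\}}|\nabla v_k|^p\,dx\le Cj\qquad(j>0).
\end{equation}

\emph{Step 3: adding the finite remainder.} Let $u_k$ solve
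\[
-\Delta_pu_k=\rho_{m_k}*\mu\ \text{ in }\Omega_k,\qquad u_k-v_k-c_k\in W_0^{1,p}(\Omega_k).
\]
We choose the constant $c_k$ so that $0$ is a median of $w_k=u_k-v_k$ on $B_0$. Test the difference of the equations for $u_k$ and $v_k$ with $T_j(w_k)-T_j(c_k)$. Since $|\nu|(\Omega)\le1$, we get $\int_{\{|w_k|<j\}}\E(\nabla v_k,\nabla w_k)\,dx\le Cj$. By \eqref{eqn:young} and \eqref{eqn:vk},
\begin{equation}\label{eqn:wk}
\int_{V\cap\{|v_k|<j,\ |w_k|<j\}}\bigl(|\nabla v_k|^p+|\nabla w_k|^p\bigr)dx\le Cj .
\end{equation}

Let $\zeta$ be either of the functions $|v_k|+(w_k)_\pm$, and let $M=\sup_k\sup_{B_0}|v_k|$. The function $(\min\{\zeta,j\}-M)_+$ vanishes on at least half of $B_0$. By \eqref{eqn:vk} and \eqref{eqn:wk}, its $p$-energy in $V$ is at most $Cj$. We apply the Sobolev--Poincar\'e inequality to it.

If $p>n$, we get $\min\{\zeta,j\}\le M+Cj^{1/p}$ in $V$ for all $j$. So $\zeta\le C$, and $\{u_k\}$ is bounded in $W^{1,p}(V)$ by \eqref{eqn:wk}.

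If $p\le n$, let $1<s<n/(n-p)$. We get
\[
|V\cap\{|v_k|+|w_k|\ge j\}|\le Cj^{-(p-1)s}\qquad(j\ge1).
\]
With \eqref{eqn:wk}, this gives $|V\cap\{|\nabla u_k|>\xi\}|\le Cj^{-(p-1)s}+Cj\xi^{-p}$ for $\xi\ge1$. Choosing $j=\xi^{p/(1+(p-1)s)}$, we obtain
\[
|V\cap\{|\nabla u_k|>\xi\}|\le C\xi^{-(p-1)r},\qquad r=\frac{ps}{1+(p-1)s}.
\]
Here $r\uparrow n/(n-1)$ as $s\uparrow n/(n-p)$.

In all cases $\{u_k\}$ is bounded in each of the spaces in Definition \ref{def:sol}(1). Lemma \ref{lem:limit} and Fatou's lemma complete the proof.
\end{proof}

\section{Examples}\label{sec:examples}

For special data, the solution constructed above belongs to a more familiar class.

\begin{corollary}\label{cor:regular}
Let $\Omega\subset\R^n$ be open.
\begin{enumerate}
\item For every nonnegative Radon measure $\mu$ on $\Omega$, equation \eqref{eqn:DE} has a $p$-superharmonic solution.
\item For every $f\in L^\infty_\loc(\Omega)$, there is a weak solution $u\in C^1(\Omega)$ to $-\Delta_pu=f$.
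\end{enumerate}
\end{corollary}

\begin{proof}
Let $u_k\to u$ be as in the proof of Theorem \ref{thm:main}.

(1) The negative parts of $u_k$ are subsolutions and are bounded in $L^{p-1}_\loc$. Hence they are locally uniformly bounded \cite[Chapter 3]{HKM}, and $u$ is locally bounded below. In Definition \ref{def:sol}(2), take nonnegative nonincreasing functions $\beta$ that approximate $\mathbf 1_{(-\infty,j)}$. This shows that $\min\{u,j\}$ is a supersolution for every $j$. So $u$ has a $p$-superharmonic representative \cite[Chapter 7]{HKM}.

(2) The right-hand sides $\rho_{m_k}*f$ are locally uniformly bounded, and $\{u_k\}$ is bounded in $L^q_\loc$ for some $q>p-1$. By the local boundedness estimates in \cite[Chapter 3]{MZ}, $\{u_k\}$ is locally uniformly bounded. By the interior $C^{1,\alpha}$ estimates \cite{DiB,Tolksdorf}, it is precompact in $C^1_\loc(\Omega)$.
\end{proof}

\begin{example}
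Let $\{x_i\}\subset\Omega$ have no accumulation point in $\Omega$, and let $a_i$ be arbitrary real numbers. Theorem \ref{thm:main} gives a solution to $-\Delta_pu=\sum_ia_i\delta_{x_i}$. For $p=n=2$ and $a_i\in2\pi\mathbb Z$, one can take $u=-\log|F|$ for a meromorphic function $F$ with prescribed zeros and poles.
\end{example}

Theorem \ref{thm:runge} also yields an analogue of Birkhoff's universal entire function.

\begin{corollary}
There is a $p$-harmonic function $u$ in $\R^n$ such that every $p$-harmonic function in $B(0,1)$ is a locally uniform limit of translates of $u$.
\end{corollary}

\begin{proof}
Let $\{h_k\}$ list a countable dense set of $p$-harmonic functions in $B(0,1)$, each infinitely often. Put $x_k=4ke_1$ and $u_0=0$. The complement of $B(0,4k-2)\cup B(x_k,1)$ is connected and unbounded. By Theorem \ref{thm:runge}, there are entire $p$-harmonic functions $u_k$ such that
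\begin{align*}
|u_k-u_{k-1}|&\le2^{-k}\quad\text{on }B(0,4k-3),\\
|u_k(\cdot+x_k)-h_k|&\le2^{-k}\quad\text{on }B(0,1-2^{-k}).
\end{align*}
Their limit $u$ satisfies $|u(\cdot+x_k)-h_k|\le2^{1-k}$ on $B(0,1-2^{-k})$.
\end{proof}

\end{document}
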